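\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bt}{{\bf t}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Optimally singular minimizers]{Optimally singular minimizers with few components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$ and every $\alpha\in(2-n/2,1)$ we construct an $\alpha$-homogeneous map from $\R^n$ to $\R^n$ that minimizes a smooth, uniformly convex functional. This range of degrees is optimal. In particular the H\"older exponent $1/2$ is sharp for minimizers from $\R^3$ to $\R^3$, and minimizers from $\R^5$ to $\R^5$ can be unbounded. We also show that singular minimizers from $\R^3$ to $\R^2$ occur for an open set of integrands, which contains polynomials.
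\end{abstract}
\maketitle

\section{Introduction}

We study how singular a map $\bu\in H^1(B_1;\R^m)$, $B_1\subset\R^n$, can be if it minimizes
\begin{equation}\label{Functional}
\int_{B_1}F(D\bu)\,dx
\end{equation}
among maps with the same boundary values. We call $F:M^{m\times n}\to\R$ \emph{regular} if it is smooth and $C^{-1}I\le D^2F\le CI$ for some $C>0$. For such $F$, minimality is equivalent to the weak form of $\dv(\nabla F(D\bu))=0$.

Minimizers are smooth when $n=2$ (Morrey) or $m=1$ (De Giorgi, Nash). In general they belong to $W^{2,2+\delta}_{loc}$, with $\delta>0$ depending on $F$; see \cite{Gi} for these results. Consequently they are H\"older continuous with an exponent above $1/2$ when $n=3$, and with some positive exponent when $n=4$. It also follows that a minimizer which is homogeneous of degree $\alpha$, and is not affine, must have
\begin{equation}\label{Necessary}
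\alpha>2-\frac n2 .
\end{equation}
The upper bound on $D^2F$ is needed for the gain $\delta>0$, by a recent example in \cite{CK}.

Singular minimizers of degree one were found by Ne\v{c}as \cite{Ne} in high dimensions, by Hao, Leonardi and Ne\v{c}as \cite{HLN} for $n\ge5$, and by \v{S}ver\'ak and Yan \cite{SY1} for $n=3$, $m=5$. Mooney and Savin \cite{MS} reached the smallest possible dimensions $n=3$, $m=2$. All these maps are Lipschitz, as is the recent planar example of Guerra and Tione \cite{GT} for a polyconvex integrand. Degrees below one were obtained by \v{S}ver\'ak and Yan \cite{SY2}. Their main family has $m=n(n+1)/2-1$ and does not fill the range \eqref{Necessary}. It gives the degrees $\alpha>3-\sqrt6\approx0.55$ for $n=3$, $m=5$, and unbounded minimizers for $n=5$, $m=14$. They also have a non-Lipschitz example with $n=4$, $m=3$.

Our main theorem says that $n$ components are enough to realize every degree below one that \eqref{Necessary} allows.

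\begin{thm}\label{main}
Let $n\ge3$ and $2-n/2<\alpha<1$. There is a regular integrand $F$ on $M^{n\times n}$ for which \eqref{Functional} has a minimizer $\bu:\R^n\to\R^n$ that is homogeneous of degree $\alpha$. Away from the origin $\bu$ is smooth and $|D\bu|$ is comparable to $|x|^{\alpha-1}$.
\end{thm}

Thus the classical estimates cannot be improved for the class of regular integrands, even with few components:
\begin{enumerate}
\item For $n=m=3$, none of the exponents in $C^{1/2}$, $W^{1,6}$, $W^{2,2}$ can be increased by an amount independent of $F$.
\item For $n=m=4$, there is no H\"older exponent independent of $F$.
\item For $n=m=5$, there are bounded discontinuous minimizers ($\alpha=0$) and unbounded minimizers ($-1/2<\alpha<0$).
\end{enumerate}

We have not been able to decide whether the whole range \eqref{Necessary} occurs with only two components, even for $n=3$. In those dimensions we strengthen the theorem of \cite{MS} in another direction. The integrand there is built with cutoff functions, whereas Hilbert's nineteenth problem concerns analytic ones.

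\begin{thm}\label{TwoComponents}
There are a regular integrand $F_1$ on $M^{2\times3}$ and a closed ball $\mathcal B\subset M^{2\times 3}$ with the following property. Every smooth convex $F$ close enough to $F_1$ in $C^4(\mathcal B)$ has a Lipschitz minimizer from $\R^3$ to $\R^2$ that is not differentiable at the origin. Among these $F$ there are real analytic regular integrands, and there are uniformly convex polynomials.
\end{thm}

To prove Theorem \ref{main} we split $\R^n=\R^p\times\R^q$ and take $\bu=(V,Z)$, with values in the same product. The map $Z$ is close to a solution of a linear transmission problem. Its energy density is a quadratic form $Q^+$ on one side of a cone and a smaller form $Q^-$ on the other. Such problems have very singular solutions, in the spirit of the linear examples in \cite{DG}, \cite{Ke}, but their integrands depend on $x$. The role of $V$ is to remove this dependence. It is supported on the side of $Q^-$, its stress is supported on the side of $Q^+$, and the two overlap only in a thin layer. The convexity produced in this layer pays for the change of coefficients. Our construction of the layer works exactly when \eqref{Necessary} holds.

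Prescribing a divergence-free stress first and finding $F$ afterwards is the method of \cite{SY1}, \cite{SY2}, where the stress comes from a null Lagrangian. From \cite{MS} we take a convex extension lemma, and the idea of letting one group of components supply convexity where the other lacks it.

Section \ref{MainProof} reduces Theorem \ref{main} to an inequality between pairs of points. Section \ref{Constructions} contains the construction and the proof of this inequality. The appendix, Section \ref{Appendix}, contains the proofs of two lemmas and of Theorem \ref{TwoComponents}.

\section{Key Proposition and Proof of Theorem \ref{main}}\label{MainProof}

Fix $n$ and $\alpha$ as in Theorem \ref{main}, and set
$$\beta=1-\alpha\in\left(0,\frac{n-2}2\right).$$
For $x_1,x_2\in S^{n-1}$ let $d(x_1,x_2)=\min\{|x_1-x_2|,|x_1+x_2|\}$.

\subsection{Extension Lemma}

\begin{defn}
A \emph{pair} consists of an odd map $\bu$ with values in $\R^n$, homogeneous of degree $\alpha$, and an even field $\sigma$ with values in $M^{n\times n}$, homogeneous of degree $-\beta$. Both are required to be smooth on $\R^n\setminus\{0\}$, with $E:=\sigma\cdot D\bu>0$. The \emph{separation} of the pair is
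$$S(x_1,x_2)=\sqrt{E(x_1)E(x_2)}-\sigma(x_1)\cdot D\bu(x_2).$$
\end{defn}

The following homogeneous version of \cite[Lemma 2.1]{MS} is proved in Section \ref{Appendix}.

\begin{lem}\label{Extension}
If a pair satisfies $S\ge c\,d^2$ on $S^{n-1}\times S^{n-1}$ for some $c>0$, then there is a regular $F$ with $\nabla F(D\bu)=\sigma$ in $B_1\setminus\{0\}$.
\end{lem}

\subsection{Key Proposition}

\begin{prop}\label{Key}
There is a pair with $\dv\sigma=0$ in $\R^n\setminus\{0\}$ and $S\ge c\,d^2$ on $S^{n-1}\times S^{n-1}$ for some $c>0$.
\end{prop}

\subsection{Proof of Theorem \ref{main}}
Take the pair from Proposition \ref{Key} and the integrand from Lemma \ref{Extension}. Since $E>0$, the gradient does not vanish on the unit sphere, so $|D\bu|$ is comparable to $|x|^{-\beta}$. As $\beta<(n-2)/2$, we have $\bu\in H^1(B_1)$. The field $\nabla F(D\bu)=\sigma$ is divergence free in $B_1\setminus\{0\}$, and $\int_{\partial B_r}|\sigma|=Cr^{n-1-\beta}\to0$ as $r\to0$. Hence it is weakly divergence free in $B_1$, and $\bu$ is a minimizer. \qed

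\section{Constructions}\label{Constructions}

This section proves Proposition \ref{Key}. The width of the layer is a small parameter $\eps$. Positive constants $c$, $C$, and the constants implicit in $O(\cdot)$, do not depend on it.

\subsection{Setup}
Let
$$p=\lceil n/2\rceil,\quad q=\lfloor n/2\rfloor,\quad k=p-1,\quad j=q-1 .$$
Then $\beta<(n-2)/2\le k\le n-2$ and $\beta<q\le p$. If $j=0$, then $n=3$ and $\alpha>1/2$. We write
$$x=(s\omega,t\zeta),\qquad s,t\ge0,\quad\omega\in S^{p-1},\quad\zeta\in S^{q-1},\qquad\tau=t/s,$$
and we divide $\R^n\setminus\{0\}$ into $\Omega^-=\{\tau\le1\}$ and $\Omega^+=\{1\le\tau\le\infty\}$.

The first $p$ rows and the last $q$ rows of our matrices will have the forms
\begin{align*}
[A,B,C]&=A\,\omega\otimes\omega+B\,\omega\otimes\zeta+C(I_p-\omega\otimes\omega)\in M^{p\times n},\\
\langle f,g,h\rangle&=f\,\zeta\otimes\omega+g\,\zeta\otimes\zeta+h(I_q-\zeta\otimes\zeta)\in M^{q\times n}.
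\end{align*}
When $q=1$ the entry $h$ has no effect on the matrix, and for stresses we take it to be zero. For functions of $(s,t)$ we have $D(v\omega)=[v_s,v_t,v/s]$, $D(z\zeta)=\langle z_s,z_t,z/t\rangle$, and
\begin{equation}\label{Div}
\begin{split}
\dv[A,B,C]&=\big(A_s+k(A-C)/s+B_t+jB/t\big)\,\omega,\\
\dv\langle f,g,h\rangle&=\big(f_s+kf/s+g_t+j(g-h)/t\big)\,\zeta .
\end{split}
\end{equation}

Subscripts $1,2$ indicate evaluation at points $x_1,x_2$. Put $\eta=\omega_1\cdot\omega_2$ and $\tilde\eta=\zeta_1\cdot\zeta_2$. If the first factor is formed at $x_1$ and the second at $x_2$, then
\begin{equation}\label{Products}
\begin{split}
[A,B,C]\cdot[\bar A,\bar B,\bar C]&=A\bar A+B\bar B+kC\bar C\\
&\quad-(1-\eta^2)(A-C)(\bar A-\bar C)-(1-\eta\tilde\eta)B\bar B,\\
\langle f,g,h\rangle\cdot\langle\bar f,\bar g,\bar h\rangle&=f\bar f+g\bar g+jh\bar h\\
&\quad-(1-\tilde\eta^2)(g-h)(\bar g-\bar h)-(1-\eta\tilde\eta)f\bar f .
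\end{split}
\end{equation}
When a homogeneous field is regarded as a function of $\tau$, it is evaluated at $(\omega,\tau\zeta)$ with $\omega,\zeta$ fixed. Primes denote derivatives in $\tau$.

For unit vectors $x_1,x_2\in\Omega^-$ let $d_0=|\tau_1\zeta_1\otimes\omega_1-\tau_2\zeta_2\otimes\omega_2|$. Then
\begin{equation}\label{Distances}
d_0^2\ge\max\{\tau_1,\tau_2\}^2(1-\eta^2),\qquad d^2\le C(d_0^2+1-\eta^2).
\end{equation}
The first bound follows from $d_0^2=\tau_1^2+\tau_2^2-2\tau_1\tau_2\eta\tilde\eta$. For the second we may assume $\eta\ge0$, and we use $|\tau_1\zeta_1-\tau_2\zeta_2|\le d_0+|\omega_1-\omega_2|$.

\subsection{The Transmission Problem}
The starting point is the following lemma, proved in Section \ref{Appendix}.

\begin{lem}\label{Transmission}
There are positive definite quadratic forms $Q^\pm$ on $M^{q\times n}$ and $\alpha$-homogeneous maps $Z^\pm=z^\pm(s,t)\zeta$, smooth in a neighborhood of $\Omega^\pm$, with the following properties. Set
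$$P^\pm=DZ^\pm,\qquad J^\pm=\tfrac12\nabla Q^\pm(P^\pm),\qquad E^\pm=J^\pm\cdot P^\pm .$$
\begin{enumerate}
\item $J^\pm$ has the form $\langle f^\pm,g^\pm,h^\pm\rangle$ and is divergence free, and $E^\pm>0$.
\item At $s=t=1$ we have
$$z^+=z^-=1,\quad g^+-f^+=g^--f^-=:M_0>0,\quad E^+=E^-,\quad z_t^->z_t^+ .$$
\item For signs $i,l$ and unit vectors $x_1\in\Omega^i$, $x_2\in\Omega^l$, let
$$S^{il}(x_1,x_2)=\sqrt{E^i(x_1)E^l(x_2)}-J^i(x_1)\cdot P^l(x_2).$$
Then $S^{++}\ge c\,d^2$, $S^{--}\ge c\,d_0^2$ and $S^{-+}\ge c$.
\end{enumerate}
\end{lem}

The first two conditions in (2) are the usual transmission conditions. The continuity of the energy density is an additional requirement, which will keep $E'$ bounded in the layer. The separation $S^{+-}$ is negative at some points, and the remaining components have to correct this.

\subsection{The Layer}
Choose a constant $\kappa$ with
$$\max\{k/2,\beta\}<k\kappa<\min\{k,\,n-2-\beta\}.$$
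This is possible because $\beta<(n-2)/2\le k\le n-2$, and it is the essential use of \eqref{Necessary}. Then
$$\tfrac12<\kappa<1,\qquad\nu:=k\kappa-\beta>0,\qquad\mu:=n-2-\beta-k\kappa>0 .$$

Take a smooth function $\bar a$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, has positive derivative on $(0,1)$, and equals $e^{-1/r}$ for small $r>0$. Put $a_0(\xi)=\bar a\big((1+\xi)/(1+\delta_0)\big)$. We fix $\delta_0>0$ so small that
\begin{equation}\label{Profile}
\int_{-\infty}^\xi a_0\ge\xi\quad\text{on }\R,\qquad4\delta_0a_0'\le\nu a_0\quad\text{on }[-\delta_0,\delta_0].
\end{equation}
The first inequality holds as soon as $\int_{-1}^0a_0\ge\delta_0$. Note also that
\begin{equation}\label{Tail}
a_0\le Ca_0'\quad\text{on }(-\infty,0].
\end{equation}
From now on $\xi=(\tau-1)/\eps$, and \emph{the layer} is the set $\{|\xi|\le1\}$.

\smallskip
{\bf The map $V$.} Let $\chi$ be smooth and nondecreasing, with $\chi=0$ for $\tau\le1/2$ and $\chi=1$ for $\tau\ge3/4$. Define
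$$b(\tau)=\chi(\tau)a_0(-\xi),\qquad w(\tau)=\int_\tau^\infty b,\qquad V=s^\alpha w(\tau)\,\omega .$$
The function $w$ is constant for $\tau\le1/2$ and zero for $\tau\ge1+\eps$, so $V$ is smooth away from the origin. We have
\begin{equation}\label{DV}
DV=s^{-\beta}[\alpha w+\tau b,\,-b,\,w],\qquad w\ge(1-\tau)b,
\end{equation}
where the inequality follows from \eqref{Profile} and the monotonicity of $\chi$.

\smallskip
{\bf The stress $T$.} By \eqref{Div}, the field
$$T=-s^{-\beta}[a,\,\ell,\,\hat\kappa a],\qquad\ell=\tau a-N,$$
with $a,N,\hat\kappa$ functions of $\tau$, is divergence free if
\begin{equation}\label{DivT}
N'+jN/\tau=(n-1-\beta-k\hat\kappa)\,a .
\end{equation}
We begin with $a=a_0(\xi)$ and $\hat\kappa=\kappa$, and we let $N$ be the solution that vanishes for $\tau\le1-\eps$. The right side of \eqref{DivT} is then $(1+\mu)a$. Since $a$ is nondecreasing,
\begin{equation}\label{NSmall}
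0\le N\le(1+\mu)(\tau-1+\eps)_+\,a .
\end{equation}
Hence we can fix $r_0\in(0,1/4)$ such that, for $\eps<r_0$ and $\tau\le1+2r_0$,
\begin{equation}\label{NBounds}
\tfrac\mu2a\le N'-a\le\mu a,\qquad\left(1+\tfrac\mu2\right)(\tau-1)\le N\le\tau a .
\end{equation}
The lower bound on $N$ comes from integrating the lower bound on $N'$ and using \eqref{Profile}.

We keep these definitions for $\tau\le1+r_0$ and change them for larger $\tau$. Using a fixed cutoff on $[1+r_0,1+2r_0]$, let $\varphi$ pass from the function $N$ above to the function $\tau$, and let $\hat\kappa$ pass from $\kappa$ to $1$. Then continue $N$ from $\tau=1+r_0$ by solving \eqref{DivT} with $a=N/\varphi$. This is a linear homogeneous equation, so $a$ stays positive. For $\tau\ge1+2r_0$ we get $\ell=0$, and $a$ is a multiple of $\tau^{-\beta}$. There $T$ is a negative multiple of $t^{-\beta}I_p$, so it is smooth across $s=0$. By \eqref{NBounds},
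\begin{equation}\label{Ell}
0\le\ell\le\big(1-c\min\{(\tau-1)_+,1\}\big)\,a\quad\text{for all }\tau .
\end{equation}
Moreover $s^{-\beta}a\ge c$ on $S^{n-1}\cap\Omega^+$.

\begin{lem}\label{Sign}
For any two points with $s_1=s_2=1$,
$$-T(x_1)\cdot DV(x_2)\ge\nu a_1w_2+b_2\left(\frac{1+\eta^2}2\,a_1-\eta\tilde\eta\,\ell_1\right),$$
and both terms on the right are nonnegative.
\end{lem}

\begin{proof}
Let $\gamma=\eta^2+\hat\kappa_1(1-\eta^2)$, so that $(1+\eta^2)/2\le\gamma\le1$. By \eqref{Products}, the left side equals
$$a_1\gamma(\alpha w_2+\tau_2b_2)+a_1w_2\big(k\hat\kappa_1+(1-\hat\kappa_1)(1-\eta^2)\big)-\eta\tilde\eta\,\ell_1b_2 .$$
Now use $\alpha w+\tau b\ge b-\beta w$, which follows from \eqref{DV}, and $k\hat\kappa_1-\beta\gamma\ge\nu$. The last assertion holds because $0\le\ell\le a$.
\end{proof}

Next let $\tau_1,\tau_2\in I:=[1-r_0,1+r_0]$ and $\eta=\tilde\eta=1$. Then
$$K(\tau_1,\tau_2):=T(\tau_1)\cdot DV(\tau_2)=-(1+\nu)a_1w_2-N_1b_2+(\tau_1-\tau_2)a_1b_2 .$$
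We claim that
\begin{equation}\label{Mixed}
\begin{split}
\partial_1\partial_2K&=\nu a_1'b_2-(N_1'-a_1)b_2'+(\tau_1-\tau_2)a_1'b_2'\\
&\ge\tfrac\nu2\,a_1'b_2+\tfrac\mu2\,a_1|b_2'| .
\end{split}
\end{equation}
Indeed, $a'\ge0\ge b'$ on $I$, and the third term can be negative only if $-\delta_0<\xi_2<\xi_1<\delta_0$. In that case $(\tau_1-\tau_2)|b_2'|\le\nu b_2/2$ by \eqref{Profile}.

The first derivatives of $K$ on the diagonal are given by
\begin{equation}\label{Sources}
\begin{split}
e&:=-\partial_1K(\tau,\tau)=(1+\nu)a'w+(N'-a)b,\\
\tilde e&:=\partial_2K(\tau,\tau)=\nu ab-Nb' .
\end{split}
\end{equation}
These functions on $I$ are nonnegative, bounded by $C$, and supported in the layer. Since $K(\tau,\tau)=0$ outside the layer, they have the same integral $\bar e$, and $c\eps\le\bar e\le C\eps$. Let $\theta,\tilde\theta$ be the smooth functions that equal $0$ to the left of the layer and $1$ to the right of it, with
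$$\theta'=e/\bar e,\qquad\tilde\theta'=\tilde e/\bar e .$$

\subsection{Euler-Lagrange Equation}
We now join $Z^-$ to a multiple of $Z^+$, and $J^-$ to a multiple of $J^+$, across the layer. The resulting fields $Z$ and $J$ will give
\begin{equation}\label{Pair}
\bu=(V,Z),\qquad\sigma=\left(\frac\Lambda{\bar e}\,T,\;J\right)
\end{equation}
for a suitable constant $\Lambda$. Write $P=DZ$. Besides $\dv J=0$ we need $\sigma'\cdot D\bu=\sigma\cdot(D\bu)'$, since $S$ must vanish to first order on the diagonal. By \eqref{Sources} this condition reads
\begin{equation}\label{Symmetry}
J'\cdot P-\Lambda\theta'=J\cdot P'+\Lambda\tilde\theta',
\end{equation}
and both sides then equal $E'/2$. Note that $(J^\pm)'\cdot P^\pm=J^\pm\cdot(P^\pm)'$, because $Q^\pm$ are quadratic forms.

Write $z^\pm=s^\alpha y^\pm(\tau)$. We define $Z=s^\alpha y(\tau)\zeta$ by $y=y^-$ for $\tau\le1-\eps$ and
$$y'=(1-\tilde\theta)(y^-)'+\tilde\theta\,\Gamma_0\,(y^+)' .$$
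Here $\Gamma_0=1+O(\eps)$ is chosen so that $y=\Gamma_0y^+$ for $\tau\ge1+\eps$. We have
$$P=y\,\bt+y'\,\bn,\qquad\bt=\langle\alpha,0,1/\tau\rangle,\quad\bn=\langle-\tau,1,0\rangle .$$

We describe $J=s^{-\beta}\langle f,g,h\rangle$ by the three functions
$$M=J\cdot\bn=g-\tau f,\qquad L=J\cdot\bt=\alpha f+jh/\tau,\qquad W=jf-\alpha h .$$
This is an invertible change of variables, since $\alpha^2+j^2>0$. Below, $L^\pm$ and $z_t^\pm$ denote values at $s=t=1$. There $E^\pm=L^\pm+M_0z_t^\pm$, so Lemma \ref{Transmission}(2) gives
\begin{equation}\label{Jump}
\Lambda_0:=M_0(z_t^--z_t^+)=L^+-L^->0 .
\end{equation}

We prescribe $W=(1-\theta)W^-+\theta\,\Gamma W^+$, with a constant $\Gamma$ to be chosen. By \eqref{Div}, $J$ is divergence free if
\begin{equation}\label{DivJ}
M'=L-jM/\tau-(n-2\beta)f .
\end{equation}
In terms of $R=Ly-My'$, condition \eqref{Symmetry} becomes
\begin{equation}\label{REquation}
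R'=\Lambda(\theta'+\tilde\theta')-2M'y'+2J\cdot(y'\bt+y\bt'+y'\bn').
\end{equation}
Equations \eqref{DivJ} and \eqref{REquation} form a linear system for $(M,R)$ near $\tau=1$. Its coefficients are bounded, because they do not contain $y''$. We solve it with $J=J^-$ to the left of the layer. With $R^\pm=L^\pm-M_0z_t^\pm$, we find that in the layer
$$M=M_0+O(\eps),\qquad R=R^-+\Lambda(\theta+\tilde\theta)+O(\eps).$$
The errors here are affine functions of $(\Lambda,\Gamma)$ with coefficients of size $O(\eps)$. The requirement $J=\Gamma J^+$ at $\tau=1+\eps$ is therefore a linear system of the form
$$M_0=\Gamma M_0+O(\eps),\qquad R^-+2\Lambda=\Gamma R^++O(\eps).$$
Since $R^+-R^-=2\Lambda_0$, it has a solution
$$\Gamma=1+O(\eps),\qquad\Lambda=\Lambda_0+O(\eps).$$
By uniqueness for ODEs, $J$ continues smoothly as $\Gamma J^+$ to the right of the layer. This completes the definition of \eqref{Pair}. The map $\bu$ is odd, and $\sigma$ is even and divergence free.

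From $Ly=R+My'$ and \eqref{Jump} we get $L=L^-+\Lambda_0\theta+O(\eps)$ in the layer. Consequently, uniformly on the unit sphere,
\begin{equation}\label{Interpolation}
J=(1-\theta)J^-+\theta J^++O(\eps),\qquad P=(1-\tilde\theta)P^-+\tilde\theta P^++O(\eps).
\end{equation}
On $I$, the definition of $y$ gives
\begin{equation}\label{PPrime}
P'=(1-\tilde\theta)(P^-)'+\tilde\theta(P^+)'-\frac{\Lambda_0}{M_0}\tilde\theta'\,\bn+O(\eps+\eps\tilde\theta').
\end{equation}
When we substitute this in the right side of \eqref{Symmetry}, the terms of size $\tilde\theta'$ cancel:
\begin{equation}\label{EPrime}
\tfrac12E'=J\cdot\big((1-\tilde\theta)(P^-)'+\tilde\theta(P^+)'\big)+O(\eps+\eps\tilde\theta').
\end{equation}
Thus $|E'|\le C$ on $I$. It follows that $E=E^\pm+O(\eps)$ on $S^{n-1}\cap\Omega^\pm$. In particular \eqref{Pair} is a pair for small $\eps$.

\subsection{Convexity Conditions}
For $r_1,r_2\in I$ put
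$$H(r_1,r_2)=J'(r_1)\cdot P'(r_2)-(\sqrt E)'(r_1)\,(\sqrt E)'(r_2).$$
Let $S(\tau_1,\tau_2)$ denote the separation for $s_1=s_2=1$ and $\eta=\tilde\eta=1$. It vanishes to first order on the diagonal, so
\begin{equation}\label{Triangle}
S(\tau_1,\tau_2)=\iint_{\mathcal T}\left(\frac\Lambda{\bar e}\,\partial_1\partial_2K+H\right)dr_1\,dr_2 .
\end{equation}
Here $\mathcal T$ is the triangle in which $r_2$ lies between $\tau_1$ and $\tau_2$, and $r_1$ lies between $\tau_1$ and $r_2$.

Along a sequence $\eps\to0$, we say that $\tau$ \emph{tends to the left edge} if $\tau\to1$ and $\limsup\xi\le-1$. It \emph{tends to the right edge} if $\tau\to1$ and $\liminf\xi\ge1$.

\begin{lem}\label{HBound}
On $I\times I$ we have $H\ge-C-C\big(\theta'(r_1)+\tilde\theta'(r_2)\big)$. If $r_1$ and $r_2$ tend to the same edge, then eventually $H\ge c-C\big(\theta'(r_1)+\tilde\theta'(r_2)\big)$.
\end{lem}

\begin{proof}
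The derivative $J'$ is determined by \eqref{DivJ} and the three relations
\begin{equation}\label{JPrime}
J'\cdot\bn=M'+f,\qquad y\,J'\cdot\bt=\tfrac12E'+\Lambda\theta'-y'J'\cdot\bn,\qquad jf'-\alpha h'=W' .
\end{equation}
Hence $|J'\cdot\bn|\le C$ and $|J'|\le C(1+\theta')$. If $r_2$ is in the layer, then
$$|J'(r_1)\cdot\bn(r_2)|\le C+C|r_1-r_2|\,\theta'(r_1)\le C,$$
because $\theta'\le C/\eps$ and $\theta'$ is supported in the layer. Together with \eqref{PPrime} and the bound on $E'$, this proves the first claim.

Suppose now that $\tau$ tends to the left edge. Then $\theta$, $\tilde\theta$ and $\eps\tilde\theta'$ tend to zero. By \eqref{Interpolation} and \eqref{EPrime}, the quantities $J,P,E,E'$ converge to the values of $J^-,P^-,E^-,(E^-)'$ at $\tau=1$. Thus \eqref{JPrime} and \eqref{PPrime} give
$$J'=(J^-)'(1)+O(\theta')+o(1),\qquad P'=(P^-)'(1)-\frac{\Lambda_0}{M_0}\tilde\theta'\,\bn+o(1).$$
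Using the bound on $J'(r_1)\cdot\bn(r_2)$ again, we obtain
$$H\ge H^--o(1)-C\big(\theta'(r_1)+\tilde\theta'(r_2)\big),$$
where $H^-$ is the value of $(J^-)'\cdot(P^-)'-((\sqrt{E^-})')^2$ at $\tau=1$. This number is the second derivative of $S^{--}(1,\tau)$ at $\tau=1$, so it is positive by Lemma \ref{Transmission}(3). The argument at the right edge is the same, with $\theta,\tilde\theta\to1$.
\end{proof}

\begin{prop}\label{Separation}
For small $\eps$, the pair \eqref{Pair} satisfies $S\ge c\,d^2$ for all unit vectors $x_1,x_2$ with $\max\{\tau_1,\tau_2\}\ge1/2$.
\end{prop}

\begin{proof}
If not, there are a sequence $\eps\to0$ and such points $x_1\ne\pm x_2$ with $\limsup S/d^2\le0$. After passing to a subsequence, $x_i\to\bar x_i$, $\tau_i\to\bar\tau_i\in[0,\infty]$, and
$$\theta(\tau_1)\to\theta_*,\qquad\tilde\theta(\tau_2)\to\tilde\theta_* .$$
We reach a contradiction in each of three cases.

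\smallskip
{\bf Case 1: $\bar x_1\ne\pm\bar x_2$.} Suppose first that $\theta_*=0$ or $\tilde\theta_*=1$. We discard the nonnegative term $-\Lambda\bar e^{-1}T(x_1)\cdot DV(x_2)$ and use \eqref{Interpolation} to get
$$\liminf S\ge(1-\theta_*)(1-\tilde\theta_*)S^{--}+(1-\theta_*)\tilde\theta_*S^{-+}+\theta_*\tilde\theta_*S^{++},$$
evaluated at $(\bar x_1,\bar x_2)$. The weights sum to one. Each term with nonzero weight is defined and positive, by Lemma \ref{Transmission}(3) and \eqref{Distances}.

Suppose next that $\theta_*>0$ and $\tilde\theta_*<1$. Then $\liminf\xi_1>-1$ and $\limsup\xi_2<1$. In particular $\bar\tau_2\le1\le\bar\tau_1$, and $s_1^{-\beta}a_1$ is bounded below. If $\bar\tau_2<1$, then $w_2$ is bounded below. If $\bar\tau_2=1$, then $b_2$ is bounded below, and either $\bar\tau_1>1$ or $\lim\eta\tilde\eta<1$. In all these situations Lemma \ref{Sign}, \eqref{Ell} and homogeneity show that $-T(x_1)\cdot DV(x_2)$ has a positive lower bound. Since $\bar e\to0$, we get $S\to\infty$.

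\smallskip
Since $S$ is even in each variable, we may assume from now on that $\bar x_1=\bar x_2$.

\smallskip
{\bf Case 2: $\bar x_1=\bar x_2$ and $\bar\tau_1\ne1$.} Eventually $T(x_1)\cdot DV(x_2)=0$, and $S$ equals $S^{--}$ or $\Gamma\Gamma_0S^{++}$. Hence $S\ge c\,d^2$ by Lemma \ref{Transmission}(3) and \eqref{Distances}.

\smallskip
{\bf Case 3: $\bar x_1=\bar x_2$ and $\bar\tau_1=1$.} By homogeneity we may evaluate $S$ at $s_1=s_2=1$. Put
$$\Delta=|\tau_1-\tau_2|,\qquad\Theta=2-\eta-\tilde\eta .$$
Both tend to zero, and $d^2$ is comparable to $\Delta^2+\Theta$. By \eqref{Products},
$$S(x_1,x_2)=S(\tau_1,\tau_2)+\frac\Lambda{\bar e}\,\mathcal A_V+\mathcal A_Z,$$
where
\begin{align*}
\mathcal A_V&=(1-\eta\tilde\eta)\,\ell_1b_2-(1-\eta^2)(1-\kappa)\,a_1(\tau_2b_2-\beta w_2),\\
\mathcal A_Z&=(1-\eta\tilde\eta)f_1(\alpha y_2-\tau_2y_2')+(1-\tilde\eta^2)(g_1-h_1)(y_2'-y_2/\tau_2).
\end{align*}
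By \eqref{NSmall}, $\ell_1=(1+o(1))a_1$. As $w\ge0$ and $\kappa>1/2$, it follows that
$$\mathcal A_V\ge a_1b_2\big((2\kappa-1)(1-\eta)+(1-\tilde\eta)-o(\Theta)\big)\ge c\,a_1b_2\,\Theta .$$
We also have $|\mathcal A_Z|\le C\Theta$. To estimate \eqref{Triangle} we introduce
$$\Phi=\frac1{\bar e}\iint_{\mathcal T}\big(a'(r_1)b(r_2)+a(r_1)|b'(r_2)|\big),\qquad\Psi=\iint_{\mathcal T}\big(\theta'(r_1)+\tilde\theta'(r_2)\big).$$
By \eqref{Mixed} and Lemma \ref{HBound},
\begin{equation}\label{Basic}
S(\tau_1,\tau_2)\ge c\,\Phi-C\Psi-C\Delta^2 .
\end{equation}
Observe that
\begin{equation}\label{Core}
a_0'(\xi)a_0(-\xi)+a_0(\xi)a_0'(-\xi)>0\quad\text{for }|\xi|<1 .
\end{equation}
Passing to a further subsequence, let $\bar\xi_i$ be the limit of the point of $[-1,1]$ nearest to $\xi_i$. In (a) and (b) below, $c$ may depend on these limits.

\smallskip
(a) \emph{$\bar\xi_1\ne\bar\xi_2$.} In the variable $\xi$, the triangle $\mathcal T$ eventually contains a fixed triangle with one side on the diagonal of $(-1,1)^2$. So $\Phi\ge c$ by \eqref{Core}. On the other hand $\Psi\le2\Delta\to0$. By \eqref{Basic}, $\liminf S(x_1,x_2)>0$.

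\smallskip
(b) \emph{$\bar\xi_1=\bar\xi_2\in(-1,1)$.} Now \eqref{Core} gives $\Phi\ge c\Delta^2/\eps^2$, while $\Psi\le C\Delta^2/\eps$ and $a_1b_2\ge c$. Thus $S(x_1,x_2)\ge\Delta^2+\Theta$ eventually.

\smallskip
(c) \emph{$\bar\xi_1=\bar\xi_2=\pm1$.} All points between $\tau_1$ and $\tau_2$ tend to the same edge. We claim that
\begin{equation}\label{Absorb}
\Psi\le C(\eps+\Delta)\,\Phi .
\end{equation}
At the left edge $b=1$. By \eqref{Sources} and \eqref{Tail}, we have $a\le C\eps a'$, $e\le C\eps a'$ and $\tilde e=\nu a$. Since $a$ is monotone, on $\mathcal T$ we have
$$e(r_1)+\tilde e(r_2)\le C\eps\,a'(r_1)+C|a(r_2)-a(\tau_1)| .$$
The quantity $|a(r_2)-a(\tau_1)|$ is the integral of $a'(r_1)$ over the slice of $\mathcal T$ at $r_2$. Its integral over $\mathcal T$ is therefore at most $\Delta\iint_{\mathcal T}a'(r_1)$, and \eqref{Absorb} follows. At the right edge $a=1$, and we have $b\le C\eps|b'|$, $\tilde e\le C\eps|b'|$ and $e\le\mu b$. Hence
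$$e(r_1)+\tilde e(r_2)\le C\eps|b'(r_2)|+C|b(r_1)-b(\tau_2)|$$
on $\mathcal T$, and we conclude in the same way using the slices at $r_1$.

By \eqref{Triangle}, \eqref{Mixed}, \eqref{Absorb} and the second part of Lemma \ref{HBound}, eventually
$$S(\tau_1,\tau_2)\ge c\,\Phi-C\Psi+c\Delta^2\ge c\Delta^2 .$$
Finally, the two coefficients in $\mathcal A_Z$ converge to the corresponding coefficients of $S^{--}$, or of $S^{++}$, at $\tau_1=\tau_2=1$. By Lemma \ref{Transmission}(3) and \eqref{Distances}, $\mathcal A_Z\ge c\,\Theta$ eventually. Therefore $S(x_1,x_2)\ge c(\Delta^2+\Theta)$, which is the last contradiction.
\end{proof}

\subsection{Proof of Key Proposition}
Fix $\eps$ as in Proposition \ref{Separation}. It remains to treat the region $\{\tau\le1/2\}$. There $T=0$ and $DV=w(0)s^{-\beta}[\alpha,0,1]$, and the separation $S=S^{--}$ degenerates on $\{t=0\}$. We correct this with a small additional stress.

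Let $\dot N(\tau)$ be smooth, equal to $\tau$ near $0$ and to $0$ for $\tau\ge1/4$. Define
$$\dot a=\frac{\dot N'+j\dot N/\tau}{n-2\beta},\qquad\dot T=-s^{-\beta}\left[\dot a,\;\tau\dot a-\dot N,\;-\frac\alpha k\,\dot a\right].$$
By \eqref{Div}, $\dot T$ is divergence free. Near $\tau=0$ the function $\dot a$ is a positive constant and the middle entry is a multiple of $\tau$, so $\dot T$ is smooth. For $s_1=s_2=1$ and $\tau_1,\tau_2\le1/2$, formula \eqref{Products} gives
\begin{equation}\label{Correction}
-\dot T(x_1)\cdot DV(x_2)=c_0\,\dot a(\tau_1)(1-\eta^2),\qquad c_0=\beta\left(1+\frac\alpha k\right)w(0)>0 .
\end{equation}

Add $\delta\dot T$ to the first $p$ rows of $\sigma$, with $\delta>0$ small. By \eqref{Correction} this does not change $E$. If $\max\{\tau_1,\tau_2\}\ge1/2$, the separation changes by $O(\delta)$, and only when $\tau_1\le1/4$ and $\tau_2\ge1/2$. For such points $d\ge c$, so the bound of Proposition \ref{Separation} persists. If $\tau_1,\tau_2\le1/2$, then \eqref{Distances} shows that the new separation, at $s_1=s_2=1$, is at least
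$$c\,d_0^2+\big(c\,\tau_1^2+\delta c_0\dot a(\tau_1)\big)(1-\eta^2).$$
For small $\delta$ the coefficient of $1-\eta^2$ has a positive minimum on $[0,1/2]$. By \eqref{Distances} again, the separation is at least a positive multiple of $d^2$. This proves Proposition \ref{Key}. \qed

\section{Appendix}\label{Appendix}

\subsection{Convex Extension}
We use the following result, \cite[Lemma 2.1]{MS}. Let $\Sigma$ be a smooth compact embedded submanifold of a Euclidean space; connectedness is not required. Suppose a smooth function $G$ and a smooth vector field ${\bf v}$ on $\Sigma$ satisfy
\begin{equation}\label{MSCondition}
G(Y)-G(X)-{\bf v}(X)\cdot(Y-X)\ge\gamma|Y-X|^2\qquad(X,Y\in\Sigma)
\end{equation}
with $\gamma>0$. Then $G$ extends to a smooth function on the whole space, with $\nabla G={\bf v}$ on $\Sigma$ and $D^2G\ge\gamma I$.

\begin{proof}[{\bf Proof of Lemma \ref{Extension}}]
Put $\hat P=D\bu/\sqrt E$ and $\hat\sigma=\sigma/\sqrt E$. These are smooth even maps on $S^{n-1}$, with $\hat\sigma\cdot\hat P=1$ and
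$$\hat\sigma(x_1)\cdot\big(\hat P(x_1)-\hat P(x_2)\big)\ge c\,d^2 .$$
Adding the same inequality with the points exchanged, we find that $|\hat P(x_1)-\hat P(x_2)|$ is comparable to $d$. Hence $\hat P$ embeds the projective space $S^{n-1}/\pm$ onto a submanifold $\Sigma_0$ of $M^{n\times n}\setminus\{0\}$.

Let $\Sigma_1$ be a round $(n-1)$-sphere in $M^{n\times n}$, with center $0$ and small radius $r$. Set $G=0$, ${\bf v}=\hat\sigma$ on $\Sigma_0$, and $G=-1/2$, ${\bf v}(X)=X$ on $\Sigma_1$. Then \eqref{MSCondition} holds on each piece. For points in different pieces its left side is $1/2+O(r)$. So $G$ has a smooth, uniformly convex extension, and $G(0)\le-1/2$ by convexity.

The set $\{G\le0\}$ is a convex body containing $0$ in its interior, and its boundary is smooth with positive curvature. Let $F_0$ be the positively $2$-homogeneous function that equals $1/2$ on this boundary. Then $F_0$ is $C^{1,1}$, and away from $0$ it is smooth with $C^{-1}I\le D^2F_0\le CI$. The vectors $\nabla F_0(\hat P)$ and $\hat\sigma$ are both normal to the boundary, and both have scalar product $1$ with $\hat P$. They therefore agree, and $\nabla F_0(D\bu)=\sigma$ by homogeneity.

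Since $\beta>0$, the set $D\bu(B_1\setminus\{0\})$ avoids a ball around $0$. Let $\psi$ be a cutoff supported in this ball and equal to $1$ near $0$, and let $F_\delta$ be a mollification of $F_0$ at scale $\delta$. Then $F_\delta$ has the same Hessian bounds as $F_0$, and it converges smoothly to $F_0$ on the support of $\nabla\psi$. For small $\delta$, the integrand $F=\psi F_\delta+(1-\psi)F_0$ has the required properties.
\end{proof}

\subsection{Solution of the Transmission Problem}

\begin{proof}[{\bf Proof of Lemma \ref{Transmission}}]
Write a matrix in $M^{q\times n}$ as $(X,Y)$, with $X\in M^{q\times p}$ and $Y\in M^{q\times q}$. We use multiples of the forms
$$Q_{A,\lambda}(X,Y)=A|X|^2+\lambda(\tr Y)^2+(1-\lambda)|Y|^2 .$$
They are positive definite if $A>0$, $\lambda<1$ and $1+j\lambda>0$. When $q=1$ they do not depend on $\lambda$. For $Z=z\zeta$ let $\pi=z_t+jz/t$ be the trace of the second block of $DZ$. The stress is
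$$J=\big\langle Az_s,\;z_t+\lambda jz/t,\;\lambda\pi+(1-\lambda)z/t\big\rangle .$$
By \eqref{Div} it is divergence free exactly when
\begin{equation}\label{Harmonic}
A(z_{ss}+kz_s/s)+\pi_t=0 .
\end{equation}
This equation does not involve $\lambda$. It says that $(A\Delta_{\R^p}+\Delta_{\R^q})Z=0$. The Frobenius method gives $\alpha$-homogeneous solutions
$$z^+=t^\alpha\,\phi^+\!\left(\frac{s^2}{At^2}\right),\qquad z^-=ts^{-\beta}\,\phi^-\!\left(\frac{At^2}{s^2}\right),$$
with $\phi^\pm$ analytic on $[0,\infty)$ and $\phi^\pm(0)=1$. The corresponding maps $Z^\pm$ are smooth near $\Omega^\pm$. We will use different parameters $(A,\lambda)$ on the two sides.

At $s=t=1$, where $z_s+z_t=\alpha z$, consider
$$M=z_t+\lambda jz-Az_s,\qquad\mathcal E=\frac{Q_{A,\lambda}(DZ)}{Mz}.$$
Suppose that $z^\pm>0$, $M^\pm>0$ and $\mathcal E^+=\mathcal E^-$. Normalize $z^\pm(1,1)=1$, which does not change $\mathcal E^\pm$, and then multiply the form on $\Omega^-$ by $M^+/M^-$. This gives the three equalities in (2). We will arrange these conditions in such a way that $Q^+-Q^-$ is positive definite.

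\smallskip
{\bf Step 1: The side $\Omega^+$.} Take $A=1/\delta$ with $\delta$ small. Since $(A\Delta_{\R^p}+\Delta_{\R^q})\pi=0$, we have
$$\pi=(q-\beta)t^{-\beta}\left(1+\delta\pi_2\frac{s^2}{t^2}+O(\delta^2)\right),\qquad\pi_2=\frac{\beta(q-2-\beta)}{2p}.$$
Integrating \eqref{Harmonic} in $s$ gives
$$Az_s=(q-\beta)t^{-\beta}\left(\frac\beta p\,\frac st+\delta\pi_2\,\frac{\beta+2}{p+2}\,\frac{s^3}{t^3}+O(\delta^2)\right).$$
The errors are estimated in $C^1$ as functions of $s/t\in[0,1]$. Thus for small $\delta$ we have $z>0$, $\pi>0$ and $z_t-z/t<0$ on $\Omega^+$. Moreover $z_s/\pi$ is an odd function of $s/t$ with positive derivative on $[0,1]$.

We compute $\mathcal E^+$ for $\lambda=1$. At $s=t=1$ let
$$\rho=\frac{Az_s}\pi=\frac\beta p+\delta\pi_2\,\frac{2(p-\beta)}{p(p+2)}+O(\delta^2).$$
Then $M=\pi(1-\rho)>0$, $(q-\beta)z=\pi+z_s=\pi(1+\delta\rho)$, and $Q_{A,1}(DZ)=\pi^2(1+\delta\rho^2)$. Hence
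\begin{equation}\label{EPlus}
\mathcal E^+=\frac{p(q-\beta)}{p-\beta}\left(1+\frac{\delta\beta}p\left(\frac{q-2-\beta}{p+2}-\frac{p-\beta}p\right)+O(\delta^2)\right).
\end{equation}
Because $\beta<q\le p$, the first factor is at most $q$ and the coefficient of $\delta$ is negative. So $\mathcal E^+<q$ for $\lambda=1$ and small $\delta$.

\smallskip
{\bf Step 2: Matching when $n\ge4$.} Here $j\ge1$. Fix $\delta$ as in Step 1 and normalize $z^+(1,1)=1$. Then
$$M^+=1+j\lambda-\big(\beta+(1+A)z_s^+\big)<1+j\lambda .$$
Thus $M^+$ vanishes at some $\lambda_0\in(-1/j,1)$, and $\mathcal E^+\to\infty$ as $\lambda\downarrow\lambda_0$. By Step 1 there is a compact interval $\mathcal I\subset(\lambda_0,1)$ on which $\mathcal E^+$ takes every value in a neighborhood of $q$. Since $Q_{A,\lambda}$ is positive definite and at least $q^{-1}(1+j\lambda)(\tr Y)^2$, the form
\begin{equation}\label{Gap}
Q_{A,\lambda}-\frac{M^+}q(\tr Y)^2
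\end{equation}
is positive definite, uniformly for $\lambda\in\mathcal I$.

On $\Omega^-$ use the parameters $(\delta',1-\delta')$. As $\delta'\to0$ the form converges to $(\tr Y)^2$, and $z^-\to ts^{-\beta}$ smoothly on $S^{n-1}\cap\Omega^-$. Consequently
$$M^-\to q,\qquad\mathcal E^-\to q,\qquad\pi\to qs^{-\beta},\qquad z_s/\pi\to-\beta\tau/q .$$
For small $\delta'$ we can therefore choose $\lambda\in\mathcal I$ with $\mathcal E^+=\mathcal E^-$. After the normalization, $Q^+-Q^-$ is close to \eqref{Gap}, and so it is positive definite.

\smallskip
{\bf Step 3: Matching when $n=3$.} Now $\pi=z_t$, and $\mathcal E^+\to2\alpha/(1+\alpha)\in(0,1)$ as $\delta\to0$ by \eqref{EPlus}. Up to a constant factor, $z^-=s^\alpha v(\sqrt A\,\tau)$, where
$$(1+r^2)v''+(1-2\alpha)rv'+\alpha^2v=0,\qquad v(0)=0,\quad v'(0)=1 .$$
As long as $v'>0$, the function $\psi=r-\alpha v/v'$ satisfies
$$\psi'=\frac{\beta+\psi(r-\alpha\psi)}{1+r^2},\qquad\psi(0)=0 .$$
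The right side is positive for $0\le\psi\le r$, and it equals $\beta<1$ when $\psi=r$. Hence $0<\psi<r$ and $\psi'>0$. Since $v$ increases and $v/v'<r/\alpha$, the derivative $v'$ never vanishes, and these inequalities hold for all $r>0$. The equation
$$r\left(\frac\psi r\right)'=\frac{\beta-\psi/r-\alpha r^2(\psi/r)^2}{1+r^2}$$
shows that $\psi/r\to0$ as $r\to\infty$.

We have $z_s^-/\pi=-\psi(\sqrt A\,\tau)/\sqrt A$, and at $r=\sqrt A$ we compute
$$\mathcal E^-=\frac{\alpha r(1+\psi^2)}{(1+r\psi)(r-\psi)} .$$
This tends to $1$ as $r\to0$ and to $0$ as $r\to\infty$. So for all small $\delta$ we can solve $\mathcal E^-=\mathcal E^+$ with $A=A^-$ in a fixed compact subset of $(0,\infty)$. With $z^\pm(1,1)=1$ we have $M=\alpha-(1+A)z_s$, and therefore $0<M^+<\alpha<M^-$. It follows that
$$Q^+-Q^-=\delta^{-1}|X|^2+Y^2-\frac{M^+}{M^-}\big(A^-|X|^2+Y^2\big)$$
is positive definite for small $\delta$.

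\smallskip
{\bf Step 4: Separation.} In every dimension we now have $\pi>0$ on both sides, so $E^\pm>0$. At $s=t=1$ we have $z_s^-<0<z_s^+$, so $z_t^->z_t^+$. This completes (1) and (2). The bound $S^{-+}\ge c$ follows from the Cauchy--Schwarz inequality for $Q^-$, since $Q^-\le(1-c)Q^+$.

For two points on the same side put $\hat P=P^\pm/\sqrt{E^\pm}$. The separation is
$$\tfrac12\sqrt{E_1^\pm E_2^\pm}\;Q^\pm(\hat P_1-\hat P_2).$$
Since $\pi>0$, it controls $|P^\pm_1/\pi_1-P^\pm_2/\pi_2|^2$, where subscripts again denote evaluation. The first block of $P^\pm/\pi$ is $(z_s/\pi)\,\zeta\otimes\omega$. On $\Omega^-$ the factor $z_s/\pi$ is an odd function of $\tau$ with nonvanishing derivative, which gives $S^{--}\ge c\,d_0^2$. In the same way $S^{++}$ controls the squared difference of the matrices $(s/t)\,\zeta\otimes\omega$. When $q\ge2$, the trace-free part of the second block of $P^+/\pi$ is
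$$\frac{z_t-z/t}\pi\left(\zeta\otimes\zeta-\frac{I_q}q\right),$$
with a strictly negative coefficient. So $S^{++}$ also controls $\min_\pm|\zeta_1\pm\zeta_2|^2$, a quantity which is zero when $q=1$. These two bounds give $S^{++}\ge c\,d^2$.
\end{proof}

\subsection{Theorem \ref{TwoComponents}}
By \cite[Theorem 1.2]{MS}, there is a regular integrand $F_0$ on $M^{2\times3}$ with a nonlinear, one-homogeneous minimizer $U$ that is smooth away from the origin. Its proof \cite[Section 2.3]{MS} shows that $DU$ embeds $S^2$ onto a surface $\Sigma$. We first change $F_0$ so that the linearized equation on $S^2$ becomes invertible.

Extend the inverse of $DU:S^2\to\Sigma$ to a smooth map $X\mapsto x(X)\in S^2$ defined near $\Sigma$, and put
$$\mathcal R(X)=X\,x(X)-U(x(X)).$$
By Euler's identity $\mathcal R=0$ on $\Sigma$. At the point $DU(x)$, $x\in S^2$, the differential of $\mathcal R$ is $Y\mapsto Yx$. Let $\psi$ be a cutoff supported in the domain of $\mathcal R$ and equal to $1$ near $\Sigma$, and define
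$$F_1=F_0+\frac\lambda2\,\psi\,|\mathcal R|^2 .$$
For small $\lambda>0$ this integrand is regular. It still has $U$ as a minimizer, because $\nabla F_1=\nabla F_0$ on $\Sigma$.

Let $\mathcal B=\{|X|\le r\}$ contain $\Sigma$ in its interior. We identify maps on $S^2$ with their one-homogeneous extensions. Near $(F_1,U)$, the formula
$$\mathcal N(F,v)=\dv(\nabla F(Dv))\big|_{S^2}$$
defines a $C^1$ map from $C^4(\mathcal B)\times C^{2,1/2}(S^2;\R^2)$ to $C^{0,1/2}(S^2;\R^2)$. Its derivative in $v$ at $(F_1,U)$ is
$$\phi\mapsto\mathcal L\phi+\lambda\dv\left(\frac{\phi\otimes x}{|x|^2}\right)\bigg|_{S^2}=\mathcal L\phi+2\lambda\phi,$$
where $\mathcal L$ is the corresponding derivative for $F_0$. The operator $\mathcal L$ is strongly elliptic on $S^2$. By G\aa rding's inequality and Schauder theory it has compact resolvent, hence discrete spectrum. We may thus fix a small $\lambda>0$ for which $\mathcal L+2\lambda$ is an isomorphism.

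By the implicit function theorem, for every $F$ close to $F_1$ in $C^4(\mathcal B)$ there is a solution $v$ of $\mathcal N(F,v)=0$ close to $U$. It is one-homogeneous and nonlinear, so it is Lipschitz and not differentiable at $0$. Since $\nabla F(Dv)$ is bounded, the equation holds weakly across the origin. If $F$ is convex, $v$ is therefore a minimizer.

Convolving $F_1$ with a narrow Gaussian gives a real analytic $F$ of this kind, with the same Hessian bounds as $F_1$. To obtain a polynomial, choose a polynomial $G$ that is close to $F_1$ in $C^4(\{|X|\le3r\})$, and let
$$F(X)=G(X)+\left(\frac{|X|}{2r}\right)^{2l}.$$
The added term is convex and tends to zero in $C^4(\mathcal B)$ as $l\to\infty$. For large $l$ its Hessian is at least $(1+|D^2G|)I$ on $\{|X|\ge3r\}$. Hence $F$ is uniformly convex, and Theorem \ref{TwoComponents} is proved. \qed

\end{document}
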